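\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbW}{\mathbb W}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\perf}{\mathrm{perf}_{\mathrm{dg}}}
\newcommand{\op}{\mathrm{op}}
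\newcommand{\id}{\mathrm{id}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Wt}{\mathrm{Wt}}
\newcommand{\Wnc}{\mathrm{W}_{\mathrm{nc}}}
\newcommand{\Wl}{\mathrm{W}^l_{\mathrm{nc}}}
\newcommand{\FIsoc}{F\text{-}\mathrm{Isoc}}

\begin{document}

\title{Noncommutative Weil conjecture in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weights of the cyclotomic Frobenius are constant in every connected family of smooth proper dg categories over a finite field. As a first application, Kontsevich's noncommutative Weil conjecture and its $l$-adic counterpart hold for all noncommutative deformations of smooth proper schemes. As a second application, they hold for all members of a family with irreducible monodromy, whether or not any member comes from algebraic geometry. We also attach $l$-adic sheaves to families of dg categories, and we prove that the $L$-functions of an arbitrary smooth proper dg category over a global function field are rational and automorphic and satisfy a functional equation. Finally, we establish the convergence of the $L$-functions of noncommutative deformations over $\bbQ$.
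\end{abstract}

\maketitle

\section{Statement of results: Zeta functions}\label{sec:intro}

Let $k=\bbF_q$, with $q=p^f$, and let $\cA$ be a smooth proper $k$-linear dg category. Its topological periodic cyclic homology groups
$$H^i(\cA):=TP_{-i}(\cA)[1/p]$$
are finite-dimensional over $W(k)[1/p]$ and carry a semilinear automorphism $\varphi$. The {\em cyclotomic Frobenius} is the linear automorphism $\mathrm F:=\varphi^f$. Its characteristic polynomial has coefficients in $\bbQ_p$. Periodicity identifies $(H^{i+2},\mathrm F)$ with $(H^i,q\mathrm F)$, so only $i=0,1$ matter.\footnote{The indexing is normalized so that, for a curve, $H^1$ is the first crystalline cohomology group with its usual Frobenius. These are the even and odd operators of \cite{Tab}.} The following two conjectures are due to Kontsevich and were formulated in this way by Tabuada \cite{Tab}. Here $l\neq p$ is a prime.

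\smallskip

{\it Conjecture $\Wnc(\cA)$: Every eigenvalue of $\mathrm F$ on $H^i(\cA)$ is algebraic over $\bbQ$, of absolute value $q^{i/2}$ at each archimedean place.}

\smallskip

{\it Conjecture $\Wl(\cA)$: Every eigenvalue of $\mathrm F$ on $H^i(\cA)$ is algebraic over $\bbQ$, and is a unit at each place above $l$.}

\smallskip

Tabuada proved them for the dg categories $\perf(X)$ of smooth proper schemes, and for twisted schemes, gluings, root stacks, orbifolds, and connective or finite-dimensional dg algebras. In each of these cases $H^i(\cA)$ is a direct summand of the cohomology of a smooth proper scheme, so that Deligne's theorem applies. Without such a description, $\mathrm F$ is not known to be induced by an endomorphism, nor its traces to count anything, and even the algebraicity of its eigenvalues is in question. The results below do not need such a description.

\subsection*{Deformation invariance}
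Let $\bbW\subset\Qbar_p^\times$ be the group of algebraic numbers which have absolute value $1$ at every place not above $p$, archimedean places included. The quotient $\Qbar_p^\times/\bbW$ is uniquely divisible. We define the {\em multiset of weights} of $\cA$ as
$$\Wt^i(\cA):=\{\,\alpha^{1/f}\;|\;\alpha \text{ an eigenvalue of } \mathrm F \text{ on } H^i(\cA)\,\}\subset \Qbar_p^\times/\bbW\,.$$
It is unchanged by finite extensions of $k$. The validity of $\Wnc(\cA)$, or of $\Wl(\cA)$, depends only on these multisets. The conjecture $\Wnc(\cA)$ and all the conjectures $\Wl(\cA)$ hold in degree $i$ exactly when every element of $\Wt^i(\cA)$ is the class of $p^{i/2}$.

Given a smooth proper dg category $\cA$ over a scheme $S$ (see \S\ref{sub:dg}), we write $\cA_x$ for its fiber at a point $x$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $S$ be a connected $\bbF_p$-scheme of finite type and $\cA$ a smooth proper dg category over $S$. The multiset $\Wt^i(\cA_x)$ does not depend on the closed point $x\in S$.
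\end{theorem}

\begin{corollary}\label{cor:main}
For all closed points $x,y\in S$, we have the equivalences of conjectures
$$\Wnc(\cA_x)\Leftrightarrow\Wnc(\cA_y)\qquad\qquad \Wl(\cA_x)\Leftrightarrow\Wl(\cA_y)\,.$$
\end{corollary}

\subsection*{$l$-adic sheaves}
Theorem \ref{thm:main} follows from a more precise statement. Write $\deg(x):=[\kappa(x):\bbF_p]$. For an $F$-isocrystal or a lisse Weil sheaf $\cE$, write $P(\cE_x,t)$ for the reverse characteristic polynomial of Frobenius at $x$. Let $\cE(c)$ be the constant twist which multiplies the eigenvalues at $x$ by $c^{\deg(x)}$.

\begin{theorem}\label{thm:sheaves}
Let $S$ be a smooth connected $\bbF_p$-variety and $\cA$ a smooth proper dg category over $S$.
\begin{itemize}
\item[(i)] There is a semisimple overconvergent $F$-isocrystal $\cH^i(\cA)$ on $S$ with $\Qbar_p$-coefficients, unique up to isomorphism, such that for every closed point $x$
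$$P(\cH^i(\cA)_x,t)=\det(\id-t\mathrm F\,|\,H^i(\cA_x))\,.$$
\item[(ii)] There are a number field $E$ and a decomposition $\cH^i(\cA)=\bigoplus_j\cE_j(c_j)$, with $c_j\in\Qbar_p^\times$ and $\cE_j$ irreducible with determinant of finite order, such that all the polynomials $P(\cE_{j,x},t)$ have coefficients in $E$ and roots in $\bbW$.
\item[(iii)] For every $l\neq p$ and every isomorphism $\Qbar_p\simeq\Qbar_l$, there is a lisse Weil $\Qbar_l$-sheaf on $S$ with the same characteristic polynomials as $\cH^i(\cA)$.
\end{itemize}
\end{theorem}

Thus, in a family, the two conjectures can fail only through the finitely many constants $c_j$.

\subsection*{Irreducible monodromy}
When the family varies enough, duality determines these constants.

\begin{theorem}\label{thm:monodromy}
Let $S$ and $\cA$ be as in Theorem \ref{thm:sheaves}. If $\cH^i(\cA)$ is irreducible, then $\Wnc(\cA_x)$ and $\Wl(\cA_x)$ hold in degree $i$, for every closed point $x$ and every $l\neq p$.

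The same is true if $\cH^i(\cA)=\cE\oplus\cE'$, where $\cE$ is irreducible and the eigenvalues of $\cE'$ at some closed point $y$ belong to $p^{i\deg(y)/2}\,\bbW$.
\end{theorem}

The condition on $\cE'$ holds, for instance, when $i=0$ and $\cE'_y$ accounts for Chern characters of objects of $\cA_y$, since these are fixed by $\mathrm F$.

\begin{remark}[Scope]
These theorems do not settle the conjectures for an arbitrary dg category. They reduce the conjectures for a whole connected family to a single fiber, and they give no information about a constant family.
\end{remark}

\begin{remark}[Strategy]
Relative topological periodic cyclic homology is a convergent $F$-isocrystal. This alone does not control weights. The Langlands correspondence of Lafforgue and Abe does, but it applies only to {\em overconvergent} $F$-isocrystals. We therefore need to control the degeneration of $\cA$ at infinity, with no resolution of singularities at our disposal. In \S\ref{sec:models} we show that a smooth proper dg algebra over $O[1/s]$ has a model over $O$ which is smooth and proper up to a fixed power of $s$. In \S\ref{sec:over} we deduce that there are enough classes whose reduction modulo $p^m$ has a pole of order at most linear in $m$. By duality, these classes span an overconvergent $F$-isocrystal.
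\end{remark}

\begin{remark}[Related work]
For families of schemes, overconvergence is a case of Berthelot's conjecture; see Ertl--Vezzani \cite{EV}. The constancy of weights in $l$-adic families is due to Deligne \cite{Del}, and Katz \cite{Katz} used it to prove the Riemann hypothesis for hypersurfaces by deformation. For dg categories, Petrov--Vaintrob--Vologodsky \cite{PVV} proved the regularity of the Gauss--Manin connection in characteristic zero, and Petrov--Vologodsky \cite{PV} gave a crystalline description of $TP$. The $L$-functions of {\em geometric} dg categories over global fields were studied in \cite{Tab2}, and $L$-functions over number fields are also considered in \cite{Periods}. The insight that overconvergence appears when categories are approximated by proper ones belongs to the refined invariants of Efimov and Scholze; see \cite{Efi,MW}. It motivated \S\ref{sec:models}, although that theory is not used here.
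\end{remark}

\section{Applications to noncommutative geometry}\label{sec:applications}

\subsection*{Noncommutative deformations}
Call a dg category over a field {\em geometric} if it is an admissible subcategory of $\perf(X)$ for some smooth proper scheme $X$. The Calabi--Yau categories attached to hypersurfaces, such as the K3 categories of cubic fourfolds, are examples. A geometric category can have deformations which are not induced by deformations of $X$, for instance in Poisson or gerby directions.

\begin{theorem}\label{thm:deformations}
Let $\cA$ be a smooth proper dg category over a connected $\bbF_p$-scheme $S$ of finite type. If the fiber at one closed point is geometric, then $\Wnc(\cA_x)$ and $\Wl(\cA_x)$ hold for every closed point $x$ and every $l\neq p$.
\end{theorem}

\subsection*{Families of small rank}
In small rank, a hypothesis on $p$-adic valuations already determines all the other absolute values.

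\begin{theorem}\label{thm:small}
Let $\cA$ be a smooth proper dg category over a smooth connected $\bbF_p$-variety. Assume that $\dim H^i(\cA_x)\leq 3$ and that the Newton polygon of $H^i(\cA_x)$ is not the same at all closed points. Then $\Wnc(\cA_x)$ and $\Wl(\cA_x)$ hold in degree $i$, for every closed point $x$ and every $l\neq p$.
\end{theorem}

\section{Statement of results: $L$-functions}\label{sec:L}

Let $\cA$ be a smooth proper dg category over an $\bbF_p$-scheme $S$ of finite type. Consider the product over the closed points
$$L^i(\cA/S;t):=\prod_{x}\det(\id-t^{\deg(x)}\mathrm F\,|\,H^i(\cA_x))^{-1}\in\bbQ_p[\![t]\!]\,.$$

\begin{theorem}\label{thm:rational}
The power series $L^i(\cA/S;t)$ is a rational function.
\end{theorem}

\subsection*{Global function fields}
Tabuada conjectured in \cite[\S4]{Tab} that noncommutative $L$-functions over $\bbQ$ admit a meromorphic continuation. The analogue over function fields holds without any hypothesis. Let $\cA$ be a smooth proper dg category over the function field of a curve over a finite field. By \cite{Toen}, it extends to a smooth proper dg category over a smooth dense open subset $U$ of the curve. Fix an isomorphism $\iota\colon\Qbar_p\simeq\bbC$.

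\begin{theorem}\label{thm:automorphic}
There are cuspidal automorphic representations $\pi_j$ of general linear groups, unramified on $U$ and with central characters of finite order, and complex numbers $z_j$, such that
$$\iota L^i(\cA/U;p^{-z})=\prod_j L_U(\pi_j,z-z_j)\,.$$
The completed function $\Lambda^i(\cA;z):=\prod_jL(\pi_j,z-z_j)$ satisfies a functional equation
$$\Lambda^i(\cA;z)=a\,p^{bz}\,\Lambda^i(\cA;i+1-z)\qquad\quad a\in\bbC^\times,\ b\in\bbZ\,.$$
If $\Wnc(\cA_x)$ holds for one closed point $x\in U$, then all the zeros of $\Lambda^i(\cA;z)$ lie on the line $\mathrm{Re}(z)=\frac{i+1}{2}$.
\end{theorem}

\subsection*{The field of rational numbers}
The convergence theorem of \cite[\S4]{Tab} assumes the noncommutative Weil conjecture for the reductions modulo $p$. For noncommutative deformations, this assumption can be removed.

\begin{theorem}\label{thm:Q}
Let $\cA$ be a smooth proper dg category over a geometrically connected affine $\bbQ$-scheme $S$ of finite type, whose fiber at some closed point is geometric. Let $y\in S(\bbQ)$ and let $\mathfrak A$ be a smooth proper model of $\cA_y$ over $\bbZ[1/N]$. Then $\Wnc(\mathfrak A_p)$ and $\Wl(\mathfrak A_p)$, for all $l\neq p$, hold for all but finitely many primes $p$. For any choice of embeddings $\bbQ_p\hookrightarrow\bbC$, the product over these primes
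$$\prod_p\det(\id-p^{-z}\mathrm F\,|\,H^i(\mathfrak A_p))^{-1}$$
converges absolutely, and does not vanish, for $\mathrm{Re}(z)>\frac i2+1$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dg categories}\label{sub:dg}
Tensor products, limits, and endomorphism algebras are derived, and we work in the corresponding $\infty$-categories. An {\em algebra} is a dg algebra. For an algebra $B$ over a commutative ring $O$, we write $\cD(B)$ for its derived category and $B^e:=B\otimes_OB^\op$. The algebra is {\em smooth} if it is perfect over $B^e$, and {\em proper} if it is perfect over $O$. A smooth proper dg category over a scheme is a quasi-coherent sheaf of dg categories which, on each affine open subset, is Morita equivalent to a smooth proper algebra.

A {\em finite cell} algebra is obtained from the base ring by freely adjoining finitely many variables, one at a time, each with a prescribed cycle as its differential. Such algebras are smooth. Every smooth proper algebra is a retract of a finite cell algebra \cite[\S2, in particular Cor.~2.13]{TV}.

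\subsection{$F$-isocrystals}\label{sub:iso}
We follow \cite[\S2]{Ked1}. Let $X$ be a smooth affine $\bbF_p$-variety with a formal lift and a lift $\sigma$ of Frobenius. An object of $\FIsoc(X)$ is a vector bundle $\cE$ on the generic fiber of the lift, with an integrable connection and a horizontal isomorphism $\sigma^*\cE\simeq\cE$. For an open immersion $X\subset Y$, an object of $\FIsoc(X,Y)$ is given by the same data on a strict neighborhood. These categories satisfy Zariski descent on $Y$. For $Y$ proper one obtains the category $\FIsoc^\dagger(X)$ of overconvergent $F$-isocrystals.

We use the following results, for $X$ smooth and connected. In (F3)--(F5), the objects are overconvergent and have $\Qbar_p$-coefficients.
\begin{itemize}
\item[(F1)] The functor $\FIsoc(X,Y)\to\FIsoc(X)$ is fully faithful \cite[Rem.~2.5 and Thm.~5.3]{Ked1}.
\item[(F2)] $X$ is covered by open subsets which are finite \'etale over an affine space \cite[Rem.~2.9]{Ked1}.
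\item[(F3)] Restriction to a dense open subset is fully faithful and preserves irreducibility. Every object has a constant twist with determinant of finite order \cite[Lems.~2.3--2.4]{Ked2}. A semisimple object is determined by the polynomials $P(\cE_x,t)$ (Tsuzuki; see \cite[Prop.~A.4.1]{Abe} and \cite{Ked2}).
\item[(F4)] If $\cE$ is irreducible with determinant of finite order, then the $P(\cE_x,t)$ have coefficients in one number field and roots in $\bbW$. For every $l\neq p$ and every embedding of this field in $\Qbar_l$, they are the characteristic polynomials of a lisse $\Qbar_l$-sheaf. See \cite[Thm.~1.3]{Ked2} and \cite{AE}, which rest on \cite{Laf,Abe}.
\item[(F5)] The $L$-function of every object is rational \cite[\S2.1]{Ked2}.
\end{itemize}

\section{Moderate models}\label{sec:models}

In this section $O:=\bbF_p[s,y_2,\dots,y_d]$ and $R:=O[1/s]$. A {\em model} of an $R$-algebra $A$ is an $O$-algebra $B$ with an equivalence $B[1/s]\simeq A$.

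Let $B$ be an $O$-algebra. A $B$-module $N$ is {\em negligible} if $s^a\id_N$ is null for some $a$. Let $\cD_s(B)$ be the triangulated category with the same objects as $\cD(B)$ and with morphism groups $\Hom(N,N')[1/s]$. It is the Verdier quotient by the negligible modules. We call $N$ {\em $s$-perfect} if it is a retract of a perfect module in $\cD_s(B)$, that is, if some $s^a\id_N$ factors through a perfect module. These modules form a thick subcategory.

When $P$ is perfect, compactness gives
$$\Hom(P,N)[1/s]=\Hom(P[1/s],N[1/s])\,.$$
In particular, an $s$-perfect module $N$ with $N[1/s]=0$ is negligible.

\begin{definition}
A model $\widetilde A$ is {\em moderate} if it is $s$-perfect over $\widetilde A^e$, and is isomorphic in $\cD_s(\widetilde A^e)$ to a bimodule $P$ which is perfect over $O$.
\end{definition}

The opposite of a moderate model is moderate. The goal of this section is the next result.

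\begin{proposition}\label{prop:model}
Every smooth proper $R$-algebra $A$ has a moderate model.
\end{proposition}

We begin with three lemmas.

\begin{lemma}\label{lem:cells}
Let $B$ be a finite cell $R$-algebra, $D$ an $O$-algebra, and $g\colon B\to D[1/s]$ a morphism. There are a finite cell model $B_0$ of $B$ and a morphism $B_0\to D$ which induces $g$.
\end{lemma}

\begin{proof}
We use induction on the number of cells. Suppose that $B$ is obtained by adjoining one variable to $B'$, and that $B'_0\to D$ has been constructed. The differential of the variable and its image under $g$ define a homology class of
$$\mathrm{fib}(B'\to D[1/s])=\mathrm{fib}(B'_0\to D)[1/s]\,.$$
After multiplication by a power of $s$, which only rescales the variable, this class lifts to $\mathrm{fib}(B'_0\to D)$. A lift defines $B_0$ together with its morphism to $D$.
\end{proof}

The next lemma uses higher homotopies in the style of Shamash \cite{Sha}. Compare also with \cite{Bur}.

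\begin{lemma}\label{lem:homotopies}
Let $E$ be an $O$-algebra with $s^b=0$ in $H_0(E)$. Then there is a morphism of $O$-algebras $O/s^{2b}\to E$.
\end{lemma}

\begin{proof}
Put $g:=s^b$ and choose $h\in E_1$ with $dh=g$. Let $U$ be the free algebra on variables $\theta_n$ of homological degree $2n-1$, for $n\geq1$, with
$$d\theta_1=g^2\,,\qquad d\theta_n=-\sum_{a+a'=n}\theta_a\theta_{a'}\quad(n\geq2)\,.$$
Filter $U$ by giving $\theta_n$ weight $n$. The associated graded algebra is the cobar resolution of the exterior algebra on $\theta_1$. Hence $U$ is quasi-isomorphic to the Koszul algebra of $g^2$, and so to $O/g^2$.

Define integers by $c_1=1$ and $c_n=-\sum_{a+a'=n}c_ac_{a'}$. Since $d(h^{2n-1})=gh^{2n-2}$, the assignment $\theta_n\mapsto c_ngh^{2n-1}$ is a morphism $U\to E$.
\end{proof}

Given morphisms of $O$-algebras $B\to E\leftarrow O/s^n$, we call $B':=B\times_EO/s^n$ a {\em shrinking} of $B$.

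\begin{lemma}\label{lem:shrink}
The morphism $B'\to B$ is invertible in $\cD_s(B'^e)$. In particular, $B'[1/s]\simeq B[1/s]$. Restriction takes $s$-perfect $B$-bimodules to $s$-perfect $B'$-bimodules.
\end{lemma}

\begin{proof}
As a $B'$-bimodule, the cone of $B'\to B$ is the cone of $O/s^n\to E$. It is restricted from an $O/s^n$-bimodule, so it is negligible. It follows that $B'^e\to B^e$ is also invertible in $\cD_s(B'^e)$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Since $O$ is regular, there is a perfect $O$-complex $V$ with $V[1/s]\simeq A$.

\smallskip\noindent{\it Step 1: a model which is $s$-perfect over $O$.}
Choose a finite cell algebra $B$ and morphisms $j\colon A\to B$ and $r\colon B\to A$ with $rj\simeq\id$. We regard this as a retraction of algebras over $A$ and hence, by left multiplication, over $\End_R(A)$. It induces morphisms of algebras
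$$A^\op=\End_A(A)\xrightarrow{r^*}\End_B(A)\xrightarrow{j^*}\End_A(A)\,,\qquad j^*r^*\simeq\id\,.$$

Lemma \ref{lem:cells} gives a finite cell model $B_0\to\End_O(V)$ of $B\to\End_R(A)$. Apply the lemma again, with $D=B_0\times_{\End_O(V)}B_0$ and $g=(\id,jr)$. We obtain a finite cell model $B_1$ and two morphisms $\alpha,\beta\colon B_1\to B_0$ over $\End_O(V)$, which induce $\id$ and $jr$.

Put $C_a:=\End_{B_a}(V)$, for $a=0,1$. Since $B_a$ is smooth, $C_a$ is perfect over $O$ and is a model of $\End_B(A)$. Let $L$ be the equalizer of the two morphisms of algebras
$$\prod_{n\geq0}C_0\rightrightarrows\prod_{n\geq0}C_1\,,\qquad (x_n)\mapsto(\alpha^*x_n)\,,\quad(x_n)\mapsto(\beta^*x_{n+1})\,.$$

We compute $L$ in the idempotent completion of $\cD_s(O)$. On it, the functor $\Pi\colon N\mapsto\prod_{n\geq0}N$ and its shift endomorphism $\mathrm{sh}$ are defined. Morphisms between perfect complexes can be tested after inverting $s$. So $\alpha^*$ is invertible, and $e:=(\alpha^*)^{-1}\beta^*$ is an idempotent of $C_0$ which induces $r^*j^*$. Write $C_0=N\oplus N'$, with $N$ the image of $e$.

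Then $L$ is the fiber of $\id-\Pi(e)\circ\mathrm{sh}$. On $\Pi N'$ this map is the identity. On $\Pi N$ it is $\id-\mathrm{sh}$, which is naturally split by partial sums and has the diagonal copy of $N$ as kernel. Hence the projection $L\to C_0$ onto the factor $n=0$ identifies $L$ with $N$. Therefore $L$ is $s$-perfect over $O$, and the morphism of algebras
$$L[1/s]\to\End_B(A)\xrightarrow{j^*}A^\op$$
is an equivalence. We replace $L$ by its opposite, which is a model of $A$.

\smallskip\noindent{\it Step 2: a model which is moreover $s$-perfect as a bimodule.}
The bimodule $A$ is perfect. By the localization theorem \cite{Nee}, there is a perfect $L$-bimodule $N$ with $N[1/s]\simeq A\oplus A[1]$. Clearing denominators, we obtain a morphism $N\to L\oplus L[1]$ whose cone $Q$ satisfies $Q[1/s]=0$.

By Step 1, $L\otimes_OL$ is $s$-perfect as a right $L$-module. So $Q$ is $s$-perfect, and hence negligible, {\em as a right $L$-module}. Let $E$ be its endomorphism algebra as a right module. The left action is a morphism $L\to E$, and Lemma \ref{lem:homotopies} gives a morphism $O/s^n\to E$. Let $L'$ be the resulting shrinking.

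As an $L'$-$L$-bimodule, $Q$ is restricted from an $(O/s^n)$-$L$-bimodule. Hence it is negligible {\em as an $L'$-bimodule}. By Lemma \ref{lem:shrink}, the bimodule $L'\oplus L'[1]$ is isomorphic in $\cD_s(L'^e)$ to the $s$-perfect bimodule $N$. Thus $L'$ is $s$-perfect over $L'^e$. It is still $s$-perfect over $O$.

\smallskip\noindent{\it Step 3: the bimodule $P$.}
Clearing denominators, choose a morphism of complexes $V\to L'$ which is invertible over $R$. Its cone $Q'$ is negligible over $O$. By Lemma \ref{lem:homotopies}, applied to $\End_O(Q')$, it is an $O/s^m$-module for some $m$. The morphism $L'\to Q'$ then factors through an $O/s^m$-linear morphism $E':=L'\otimes_OO/s^m\to Q'$.

Let $\widetilde A:=L'\times_{E'}O/s^m$. Since $E'$ is an $O/s^m$-algebra, its $\widetilde A$-bimodule structure is the restriction of its $O/s^m$-module structure along
$$\widetilde A^e\to O/s^m\otimes_OO/s^m\to O/s^m\,.$$
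Restricting $Q'$ in the same way makes it a negligible $\widetilde A$-bimodule, and makes $L'\to E'\to Q'$ a morphism of $\widetilde A$-bimodules. The fiber $P$ of this morphism has underlying complex $V$, and $P\simeq L'\simeq\widetilde A$ in $\cD_s(\widetilde A^e)$. By Lemma \ref{lem:shrink}, $\widetilde A$ is $s$-perfect over $\widetilde A^e$.
\end{proof}

\section{Topological periodic cyclic homology in families}\label{sec:TP}

This section puts the Gauss--Manin $F$-isocrystal in the form that we need. The constructions follow \cite{AMN,BMS,NS}. The descent along copies of a spherical monoid ring is as in \cite{LW}.

\subsection{The relative theory}\label{sub:relative}
Let $M$ be the monoid $\bbN^d$ or $\bbZ\times\bbN^{d-1}$, and let $\bbS[M]$ be its spherical monoid ring. Put $R_0:=\bbF_p[M]$. Let $\widehat R_0$ be the $p$-adic completion of $\bbZ[M]$, with the Frobenius lift $\sigma$ raising monomials to the $p$-th power. For an $R_0$-algebra $B$, put
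$$T(B):=THH(B/\bbS[M])\,,\quad X(B):=T(B)^{hS^1}\,,\quad Y(B):=(T(B)^{tC_p})^{hS^1}\,.$$
These are lax symmetric monoidal functors of the category of perfect $B$-modules, and they are natural in $M$. For algebras over $\bbF_p[\bbZ\times\bbN^{d-1}]$, the two choices of $M$ give the same functors. There are multiplicative natural transformations $\can,\varphi\colon X\to Y$. The first is $\bbS[M]$-linear, and the second raises monomials to the $p$-th power \cite[\S11.1]{BMS}.

We recall from \cite[\S IV.4]{NS} and \cite[\S6]{BMS} that $THH(\bbF_p)$ is an $S^1$-equivariant $\bbZ$-algebra, and that
$$\pi_*T(R_0)=R_0[u]\,,\qquad\pi_*X(R_0)=\widehat R_0[u,v]/(uv-p)\,,\qquad\pi_*Y(R_0)=\widehat R_0[v^{\pm1}]\,.$$
Here $u$ has degree $2$, $v$ has degree $-2$, $\varphi(v)=pv$, and $\varphi=\sigma$ in degree $0$. For every $B$ we have
\begin{equation}\label{eq:uv}
X(B)/v\simeq T(B)\,,\qquad X(B)/u\simeq HH(B/R_0)^{hS^1}\,.
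\end{equation}
If $T(B)$ is bounded below, then $Y(B)=T(B)^{tS^1}=X(B)[1/v]$ by \cite[Lem.~II.4.2]{NS}.

Now let $A$ be smooth and proper over $R_0$. Then $T(A)$ is a dualizable $S^1$-equivariant $T(R_0)$-module, with dual $T(A^\op)$. Since $R_0[u]$ is regular and even, $T(A)$ lies in the thick subcategory generated by the unit \cite[Thm.~2.15]{AMN}. Hence $X(A)$ is a perfect $X(R_0)$-module. Moreover, on smooth proper algebras, $X$ and $Y$ are symmetric monoidal, and they commute with base change along any morphism of equivariant commutative ring spectra out of $T(R_0)$. Put
$$D^i(A):=\pi_{-i}X(A)[1/p]=\pi_{-i}Y(A)[1/p]\,.$$

\begin{lemma}\label{lem:projective}
The $\widehat R_0[1/p]$-module $D^i(A)$ is finite projective, with dual $D^{-i}(A^\op)$, and $\varphi$ induces an isomorphism $\sigma^*D^i(A)\simeq D^i(A)$.
\end{lemma}

\begin{proof}
The map $X(A)\otimes_{X(R_0),\varphi}Y(R_0)\to Y(A)$ is a monoidal transformation between symmetric monoidal functors, evaluated on a dualizable object. It is therefore invertible. Since $\sigma$ is flat, this gives the last claim.

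It follows that each Fitting ideal $J$ of $D^i(A)$ is generated by $\sigma(J)$. By flatness, the same holds for $J\cap\widehat R_0$. Its image in the domain $R_0$ thus equals its own Frobenius power, and so is zero or the unit ideal. Hence $J$ is zero or the unit ideal, and $D^i(A)$ is projective. Consequently, duality and base change pass from $X(A)[1/p]$ to its homotopy groups.
\end{proof}

We write $\langle-,-\rangle$ for the duality pairing. It is induced by the diagonal bimodule.

\subsection{The connection}\label{sub:connection}
For $r\geq0$, put $X^{(r)}(B):=THH(B/\bbS[M^{r+1}])^{hS^1}$. Let $\Gamma$ be the divided power envelope of the diagonal $\bbZ[M^{r+1}]\to\bbZ[M]$, with its filtration $I^{[n]}$. Let $\cP^{(r)}_n$ be the $p$-adic completion of $\Gamma/I^{[n+1]}$. After inverting $p$, this is the usual ring of principal parts of order $n$.

\begin{lemma}\label{lem:jets}
The homotopy groups of $X^{(r)}(R_0)$ are even. There are ring homomorphisms $\pi_0X^{(r)}(R_0)\to\cP^{(r)}_n$ extending the identity of $\bbZ[M^{r+1}]$. They are compatible with varying $n$, with the cosimplicial structure, with localization of $M$, and with Frobenius.
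\end{lemma}

\begin{proof}
We have $THH(R_0/\bbS[M^{r+1}])=THH(\bbF_p)\otimes_\bbZ H$, where $H:=HH(\bbZ[M]/\bbZ[M^{r+1}])$. The homotopy groups of $H$ are even, with $\pi_{2a}H=I^{[a]}/I^{[a+1]}$. The ring $\pi_0H^{hS^1}$ is the Hodge-completed derived de Rham complex \cite{Ant}, which is the completion of $\Gamma$ along the $I^{[a]}$ \cite[Ch.~VIII, \S2.2]{Ill}.

The homotopy fixed point spectral sequence for $X^{(r)}(R_0)$ is therefore even, and $p$ is detected in it by $uv$. Comparing associated graded rings, we see that $\pi_0X^{(r)}(R_0)$ is the completion of $\Gamma$ along the ideals $\sum_{a\leq m}p^{m-a}I^{[a]}$. The closure of the $m$-th ideal is $v^m\pi_{2m}X^{(r)}(R_0)$, and $\can$ is bijective on $\pi_0$.

For $m\geq n$, the $m$-th ideal maps into $p^{m-n}\cP_n^{(r)}$, so $\Gamma\to\cP^{(r)}_n$ extends by continuity. The Frobenius is continuous because $\varphi(v)=pv$. Finally, $\cP^{(r)}_n$ has no torsion, so all the compatibilities can be checked on $\bbZ[M^{r+1}]$, where they are clear.
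\end{proof}

Let $A$ be smooth and proper. The module $X^{(r)}(A)$ is the base change of $X(A)$ along each of the $r+1$ maps $X(R_0)\to X^{(r)}(R_0)$. By Lemmas \ref{lem:projective} and \ref{lem:jets}, this descent datum gives $D^i(A)$ a stratification compatible with $\varphi$. Equivalently, it gives an integrable connection $\nabla$ for which $\varphi$ is horizontal. Thus
$$D^i(A)\in\FIsoc(\Spec R_0)\,.$$
Let $e_1,e_2\colon X\to X^{(1)}$ be the two cofaces. For $x\in D^{-i}(A^\op)$ and $y\in D^i(A)$, the definition of $\nabla$ gives
\begin{equation}\label{eq:nabla}
\langle e_1x,e_2y\rangle\longmapsto\langle x,y\rangle+\langle x,\nabla y\rangle\ \in\ \cP^{(1)}_1[1/p]=(\widehat R_0\oplus\widehat\Omega^1)[1/p]\,.
\end{equation}

\subsection{The fibers}\label{sub:fibers}
Let $x$ be a closed point of $\Spec R_0$. Let $M_\infty:=M[1/p]$, and let $A_\infty$ be the base change of $A$ to the perfection $\bbF_p[M_\infty]$. We have maps compatible with Frobenius
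$$T(A)\to THH(A_\infty/\bbS[M_\infty])\xleftarrow{\ \simeq\ }THH(A_\infty)\to THH(A_x)\,,$$
where the equivalence is \cite[Prop.~11.7]{BMS}. For $A=R_0$ they induce a Frobenius-equivariant lift $\widehat R_0\to W(\kappa(x))$ of $x$, which must be the Teichm\"uller lift. By base change, the fiber of the $F$-isocrystal $D^i(A)$ at $x$ is $(H^i(A_x),\varphi)$.

\section{Overconvergence}\label{sec:over}

We return to $O=\bbF_p[\bbN^d]$ and $R=O[1/s]$. Let $A$ be a smooth proper $R$-algebra and $\widetilde A$ a moderate model of it, with bimodule $P$.

\subsection{Bounded torsion}
Call a graded $\pi_*X(O)$-module $N$ {\em $s$-finite} if $s^aN$ is finitely generated for some $a$. As $\pi_*X(O)$ is noetherian, these modules form a Serre subcategory. The $s$-power torsion of such a module is killed by a single power of $s$.

\begin{proposition}\label{prop:finite}
For every $m\geq1$, the module $\pi_*(X(\widetilde A)/p^m)$ is $s$-finite, and
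$$(X(\widetilde A)/p^m)[1/s]\simeq X(A)/p^m\,.$$
\end{proposition}

\begin{proof}
Since $p=uv$, it suffices to prove the same claims for the two modules in \eqref{eq:uv}.

\smallskip\noindent{\it Modulo $v$.}
Clearly $T(\widetilde A)[1/s]=T(A)$. Consider the exact functor $N\mapsto THH(\widetilde A/\bbS[\bbN^d];N)$ from $\widetilde A^e$-modules to $T(O)$-modules. It respects multiplication by $s$. It sends $\widetilde A^e$ to $\widetilde A\otimes_OT(O)$, whose homotopy is $s$-finite because $\widetilde A$ is $s$-perfect over $O$. Hence it sends every $s$-perfect bimodule to a module with $s$-finite homotopy. In particular this holds for $\widetilde A$, whose image is $T(\widetilde A)$.

\smallskip\noindent{\it Modulo $u$.}
Put $H:=HH(\widetilde A/O)$. The spectrum $H^{hC_p}$ is the cone of multiplication by $pv$ on $H^{hS^1}$ \cite[Lem.~IV.4.12]{NS}, and $p=0$ in $O$. So $H^{hS^1}$ is a natural retract of $H^{hC_p}$, and it suffices to treat $H^{hC_p}$.

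For $\widetilde A$-bimodules $N$ and $N'$, let $G(N,N')$ be the cyclic tensor product over $\widetilde A$ of $2p$ factors, alternately equal to $N$ and $N'$. In other words,
$$G(N,N')=N^{\otimes p}\otimes_{(\widetilde A^e)^{\otimes p}}N'^{\otimes p}\,,$$
where the tensor powers are over $O$ and one of the two actions on $N'^{\otimes p}$ is twisted by a cyclic permutation. Rotation makes $G$ a functor to $O$-complexes with $C_p$-action. It sends $(s^a\id,s^b\id)$ to multiplication by $s^{p(a+b)}$. By edgewise subdivision, $G(\widetilde A,\widetilde A)$ is $H$ with its action of $C_p\subset S^1$.

As $\widetilde A$ is moderate, some $s^a\id_{\widetilde A}$ factors through a perfect bimodule $N$, and some $s^b\id_{\widetilde A}$ factors through $P$. Hence $s^{p(a+b)}\id_H$ factors equivariantly through $G:=G(N,P)$.

The complex $G$ is perfect over $O$, because $N^{\otimes p}$ is perfect over $(\widetilde A^e)^{\otimes p}$ and $P^{\otimes p}$ is perfect over $O$. By its finite Postnikov filtration and the periodicity of the cohomology of $C_p$, the module $\pi_*G^{hC_p}$ is finitely generated over $O[v]$, and $G^{hC_p}[1/s]\simeq G[1/s]^{hC_p}$. The factorization shows that $\pi_*H^{hC_p}$ is $s$-finite. It also makes the map $H^{hC_p}[1/s]\to H[1/s]^{hC_p}$ a retract of the corresponding equivalence for $G$.
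\end{proof}

\subsection{Classes of moderate growth}

\begin{definition}
A class $y\in\pi_nX(A)$ is {\em moderate} if there is an integer $c$ such that, for every $m\geq1$, the image of $s^{cm}y$ in $\pi_n(X(A)/p^m)$ lifts to $\pi_n(X(\widetilde A)/p^m)$.
\end{definition}

\begin{proposition}\label{prop:dense}
The $\widehat R$-module $\pi_nX(A)$ is generated by finitely many moderate classes.
\end{proposition}

\begin{proof}
Write $X:=X(A)$ and $\widetilde X:=X(\widetilde A)$. The homotopy groups of $X$ are finitely generated over $\widehat R$. By Nakayama's lemma, it suffices to show that every $y_1\in\pi_n(X)/p$ is the reduction of a moderate class.

Choose $e$ such that $p^e$ kills the $p$-power torsion of $\pi_{n-1}X$. Consider the exact sequences
$$0\to\pi_n(X)/p^m\to\pi_n(X/p^m)\to\pi_{n-1}(X)[p^m]\to0\,.$$
Reduction from $m+e$ to $m$ acts by $p^e$ on the right-hand terms. Therefore
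\begin{equation}\label{eq:ML}
\mathrm{im}\big(\pi_n(X/p^{m+e})\to\pi_n(X/p^m)\big)=\pi_n(X)/p^m\,.
\end{equation}
By Proposition \ref{prop:finite}, some $s^b$ kills the $s$-power torsion of $\pi_{n-1}(\widetilde X/p^{e+1})$. Moreover, some $s^ay_1$ lifts to a class $z_1\in\pi_n(\widetilde X/p)$.

We construct compatible elements $y_m\in\pi_n(X)/p^m$ such that $s^{a+(m-1)b}y_m$ lifts to a class $z_m\in\pi_n(\widetilde X/p^m)$. Suppose that $y_m$ and $z_m$ are given, and consider the cofiber sequence
$$\widetilde X/p^{e+1}\to\widetilde X/p^{m+e+1}\to\widetilde X/p^m\,.$$
The boundary of $z_m$ lies in $\pi_{n-1}(\widetilde X/p^{e+1})$. It vanishes after inverting $s$, because $y_m$ lifts to $\pi_nX$. Hence it is killed by $s^b$, and $s^bz_m$ lifts to $\pi_n(\widetilde X/p^{m+e+1})$. Let $z_{m+1}$ be the reduction of such a lift modulo $p^{m+1}$, and put $y_{m+1}:=s^{-a-mb}z_{m+1}$. This class reduces to $y_m$, and it belongs to $\pi_n(X)/p^{m+1}$ by \eqref{eq:ML}.

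The $y_m$ define an element of the $p$-adically complete module $\pi_nX$. It is moderate, with $c=a+b$.
\end{proof}

\subsection{The overconvergent structure}
Consider the ring
$$R^\dagger:=\{g\in\widehat R\;|\;\text{there is } c \text{ such that } s^{cm}g\in\widehat O+p^m\widehat R\text{ for all }m\geq1\}\,.$$
It is the weak completion of $\widehat O[1/s]$ over $\widehat O$. It is noetherian \cite{Ful}, it contains $p$ in its Jacobson radical, and its completion is $\widehat R$. So $R^\dagger\to\widehat R$ is faithfully flat. The ring $R^\dagger[1/p]$ is the union of the rings of functions on the strict neighborhoods $\{|s|\geq\lambda\}$, with $\lambda<1$, in the closed unit polydisc. It is stable under $\sigma$ and under the partial derivatives $\partial$ with respect to $s,y_2,\dots,y_d$.

\begin{lemma}\label{lem:growth}
Let $x\in\pi_iX(A^\op)$ and $y\in\pi_{-i}X(A)$ be moderate with respect to $\widetilde A^\op$ and $\widetilde A$. Then $\langle x,y\rangle$, $\langle x,\varphi y\rangle$, and $\langle x,\nabla_\partial y\rangle$ belong to $R^\dagger$.
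\end{lemma}

\begin{proof}
Since $P$ is perfect over $O$, it defines an $O$-linear functor from perfect $\widetilde A^\op\otimes_O\widetilde A$-modules to perfect $O$-modules. For $Z=X$, $Y$, or $X^{(1)}$, we obtain a pairing
$$Z(\widetilde A^\op)\otimes Z(\widetilde A)\to Z(O)\,.$$
It is compatible with the duality pairing of $A$, because $P[1/s]\simeq A$. It is $\bbZ$-bilinear, so it can be reduced modulo $p^m$. Choose a constant $c$ which works for both $x$ and $y$.

Take $Z=X$ and pair lifts of $s^{cm}x$ and $s^{cm}y$. This gives $s^{2cm}\langle x,y\rangle\in\widehat O+p^m\widehat R$.

Take $Z=Y$, and apply $\can$ to the first lift and $\varphi$ to the second. Since $\varphi(s^{cm}y)=s^{pcm}\varphi(y)$, this gives $s^{(p+1)cm}\langle x,\varphi y\rangle\in\widehat O+p^m\widehat R$.

Finally, take $Z=X^{(1)}$, and apply $e_1$ to the first lift and $e_2$ to the second. By Lemma \ref{lem:jets}, $\pi_0(X^{(1)}(O)/p^m)=\pi_0(X^{(1)}(O))/p^m$ maps to $(\widehat O\oplus\widehat\Omega^1_{\widehat O})/p^m$. The two copies of $s$ go to $s$ and $s+ds$. By \eqref{eq:nabla}, the element
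$$s^{cm}(s+ds)^{cm}\big(\langle x,y\rangle+\langle x,\nabla y\rangle\big)$$
has coefficients in $\widehat O+p^m\widehat R$. Since $(s-cm\,ds)(s+ds)^{cm}=s^{cm+1}$, we conclude that $s^{2cm+1}\langle x,\nabla_\partial y\rangle\in\widehat O+p^m\widehat R$.
\end{proof}

\begin{proposition}\label{prop:local}
The $F$-isocrystal $D^i(A)$ is the restriction of an object of $\FIsoc(\Spec R,\Spec O)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:dense}, we can choose moderate generators $x_1,\dots,x_r$ of $D^{-i}(A^\op)$ and $y_1,\dots,y_r$ of $D:=D^i(A)$. By duality, $y\mapsto(\langle x_a,y\rangle)_a$ embeds $D$ in $\widehat R[1/p]^r$. Its image is that of the matrix $(\langle x_a,y_b\rangle)$, whose entries lie in $R^\dagger$ by Lemma \ref{lem:growth}.

Let $D^\dagger$ be the image of the same matrix over $R^\dagger[1/p]$, that is, the $R^\dagger[1/p]$-span of the $y_b$. By faithful flatness,
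$$D^\dagger\otimes_{R^\dagger}\widehat R=D\,,\qquad D^\dagger=D\cap R^\dagger[1/p]^r\,,$$
and $D^\dagger$ is finite projective. The second equality and Lemma \ref{lem:growth} show that $D^\dagger$ contains $\varphi y_b$ and $\nabla_\partial y_b$. Hence $D^\dagger$ is stable under $\varphi$ and $\nabla$. The map $\sigma^*D^\dagger\to D^\dagger$ is bijective, since it becomes so over $\widehat R$. Being finitely presented, these data are defined on a strict neighborhood.
\end{proof}

\begin{proposition}\label{prop:chart}
Let $\pi\colon U=\Spec R_1\to\bbA^d_{\bbF_p}$ be finite \'etale, and let $A$ be a smooth proper $R_1$-algebra. There is an object of $\FIsoc^\dagger(U)$ whose fiber at each closed point $x$ is $(H^i(A_x),\varphi)$.
\end{proposition}

\begin{proof}
The algebra $A$ is smooth and proper over $\bbF_p[t_1,\dots,t_d]$, so we have $D^i(A)\in\FIsoc(\bbA^d)$. We first show that this object is overconvergent.

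The space $\bbP^d$ is covered by $\bbA^d$ and the charts $Y_j$ with coordinates $s=1/t_j$ and $t_a/t_j$, for $a\neq j$. On $Y_j\cap\bbA^d$, the two systems of coordinates generate the same monoid $\bbZ\times\bbN^{d-1}$. So the restriction of $D^i(A)$ to $Y_j\cap\bbA^d$ is $D^i(A[1/t_j])$. By Proposition \ref{prop:local}, it comes from $\FIsoc(Y_j\cap\bbA^d,Y_j)$. By (F1), these objects glue to an object of $\FIsoc(\bbA^d,\bbP^d)=\FIsoc^\dagger(\bbA^d)$.

The constructions of \S\ref{sec:TP} are multiplicative. Hence $D^0(R_1)$ is a commutative algebra in $\FIsoc(\bbA^d)$, and $D^i(A)$ is a module over it. By \'etale base change, $\pi_*T(R_1)=R_1[u]$, so $\pi_0X(R_1)$ is the finite \'etale lift of $R_1$. Derivations and Frobenius extend uniquely to this lift, and so $D^0(R_1)=\pi_*\mathcal O_U$.

It follows that $D^i(A)=\pi_*\cE$ for some $\cE\in\FIsoc(U)$. The identification in \S\ref{sub:fibers} respects the module structure, so $\cE$ has the required fibers. Finally, $\cE$ is a direct summand of the overconvergent object $\pi^*\pi_*\cE$, so it is overconvergent by (F1).
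\end{proof}

\section{Proof of Theorems \ref{thm:sheaves}, \ref{thm:main}, and \ref{thm:monodromy}}

\subsection*{Proof of Theorem \ref{thm:sheaves}}
By (F2), we can cover $S$ by non-empty open subsets $U_0,\dots,U_n$ which are finite \'etale over an affine space. On each $U_a$, take the object of Proposition \ref{prop:chart}, extend its coefficients to $\Qbar_p$, and let $\cH_a$ be its semisimplification.

On $U_a\cap U_0$, the objects $\cH_a$ and $\cH_0$ are semisimple with the same characteristic polynomials. By (F3), there is an isomorphism $g_a\colon\cH_a\to\cH_0$ there. Again by (F3), the isomorphisms $g_b^{-1}g_a$ extend uniquely to $U_a\cap U_b$ and satisfy the cocycle condition. So the $\cH_a$ glue to an object $\cH^i(\cA)$. It is semisimple and unique by (F3). This proves (i).

Write each irreducible summand as a constant twist of an object with determinant of finite order. Then (ii) follows from (F4). For (iii), twist the $l$-adic sheaf attached to $\cE_j$ by the image of $c_j$ in $\Qbar_l^\times$, and take the sum over $j$.\qed

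\subsection*{Proof of Theorem \ref{thm:main}}
When $S$ is a smooth variety, Theorem \ref{thm:sheaves}(ii) shows that $\Wt^i(\cA_x)$ consists of the classes of the $c_j$, each repeated $\mathrm{rank}(\cE_j)$ times. This does not depend on $x$.

In general, two closed points of $S$ are joined by a chain of irreducible curves. We apply the smooth case to their normalizations. This suffices, because $\Wt^i$ is invariant under a finite extension $k'/k$. Indeed, by base change, $H^i$ is tensored with $W(k')$ and $\mathrm F$ is raised to the power $[k':k]$. Corollary \ref{cor:main} follows at once.\qed

\subsection*{Proof of Theorem \ref{thm:monodromy}}
By the functional equation of \cite{Tab}, the eigenvalues of $\mathrm F$ on $H^i(\cA_x)$, counted with multiplicity, are permuted by
\begin{equation}\label{eq:symmetry}
\alpha\mapsto p^{i\deg(x)}/\alpha\,.
\end{equation}
Hence $\Wt^i(\cA_x)$ is stable under the involution $c\mapsto p^i/c$ of $\Qbar_p^\times/\bbW$. Since this group is uniquely divisible, the only fixed point of the involution is $p^{i/2}$.

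By Theorem \ref{thm:sheaves}(ii), the irreducible object $\cE$ contributes copies of a single class $c$. By hypothesis, $\cE'$ contributes copies of $p^{i/2}$. If $c\neq p^{i/2}$, then $p^i/c$ would be a third class in the multiset. Hence $c=p^{i/2}$.\qed

\section{Proof of Theorems \ref{thm:deformations} and \ref{thm:small}}

\subsection*{Proof of Theorem \ref{thm:deformations}}
Let $\cA_y$ be an admissible subcategory of $\perf(X)$. Then $H^i(\cA_y)$ is a Frobenius-equivariant direct summand of $H^i(\perf(X))$. The conjectures hold for $\perf(X)$ by \cite[\S1]{Tab}, so they hold for $\cA_y$. Corollary \ref{cor:main} transfers them to every fiber.\qed

\subsection*{Proof of Theorem \ref{thm:small}}
An object of rank one has constant slope, by (F3). So some $\cE_j$ has rank at least $2$. Its class $c_j$ accounts for more than half of $\Wt^i(\cA_x)$, and is therefore fixed by the involution $c\mapsto p^i/c$. At most one element of the multiset remains, and it must be fixed too. Hence all the weights are equal to $p^{i/2}$.\qed

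\section{Proof of Theorems \ref{thm:rational}, \ref{thm:automorphic}, and \ref{thm:Q}}

\subsection*{Proof of Theorem \ref{thm:rational}}
The $L$-function is multiplicative with respect to stratifications, so we may assume that $S$ is a smooth connected variety. It is then the $L$-function of $\cH^i(\cA)$, which is rational by (F5).\qed

\subsection*{Proof of Theorem \ref{thm:automorphic}}
Write $\cH^i(\cA)=\bigoplus_j\cE_j(c_j)$ on $U$, and choose $z_j$ with $\iota(c_j)=p^{z_j}$. Abe's correspondence \cite[Thm.~4.2.2]{Abe} attaches to $\cE_j$ a cuspidal representation $\pi_j$, with central character of finite order, which has the same local factors on $U$. This gives the first formula.

By \eqref{eq:symmetry} and (F3), the dual of $\cH^i(\cA)$ is its constant twist by $p^{-i}$. Hence the multiset of representations $\pi_j\otimes|\det|^{i/2-z_j}$ is stable under passage to the contragredient. The functional equation is then the product of the standard functional equations of the $L(\pi_j,z)$.

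If $\Wnc(\cA_x)$ holds for some $x$, then $\mathrm{Re}(z_j)=i/2$ for every $j$. The last claim follows, because the zeros of $L(\pi_j,z)$ have real part $1/2$ \cite[Thm.~VI.10]{Laf}.\qed

\subsection*{Proof of Theorem \ref{thm:Q}}
Enlarge $N$. By \cite{Toen}, we can spread $\cA$ out to a smooth proper dg category over a $\bbZ[1/N]$-scheme $\mathfrak S$ of finite type. We may assume that the fibers $\mathfrak S_p$ are geometrically connected, and that $y$ extends to a section along which the family restricts to $\mathfrak A$.

The closed point with geometric fiber spreads out as well, together with its smooth proper scheme and its admissible embedding. So, after enlarging $N$ again, each $\mathfrak S_p$ has a closed point with geometric fiber. Theorem \ref{thm:deformations} gives the conjectures for $\mathfrak A_p$.

Finally, $\dim H^i(\mathfrak A_p)$ is at most the total dimension of $HH_*(\mathfrak A_p)$. This is bounded independently of $p$, since $HH(\mathfrak A)$ is a perfect $\bbZ[1/N]$-complex; see \cite{Tab}. The logarithm of the Euler product is therefore dominated by a constant multiple of $\sum_p\sum_{n\geq1}p^{n(i/2-\mathrm{Re}(z))}$, which converges for $\mathrm{Re}(z)>\frac i2+1$.\qed

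\end{document}
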